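\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ba}{\mathbf{a}}
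\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\tld}[1]{\widetilde{#1}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{A period map for local models of Galois deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, purely local proof of the local model theorem of Le, Le Hung, Levin and Morra for tamely potentially crystalline Emerton--Gee stacks, including the assertion that the deformation rings of semisimple representations are domains. The local model diagram comes from a truncated crystalline period map, and is canonical and global. The unibranch property at torus fixed points comes from Noether normalization. For Hodge--Tate weights in $[0,h]$, the inexplicit genericity hypothesis of the original theorem is replaced by depth $\max\{2h,h+2\}$.
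\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we reprove the main theorem of Le, Le Hung, Levin and Morra \cite[Theorems 1.4.3 and 7.3.2]{LLLM}, which describes the singularities of generic tamely potentially crystalline deformation rings by means of projective varieties. The new proof is effective, and so it also settles their conjecture that a combinatorial genericity condition suffices.

\subsection{Motivation}

Kisin \cite{Kis09} showed that the components of potentially Barsotti--Tate deformation rings can be studied with local models of Shimura varieties. For larger Hodge--Tate weights, a Breuil--Kisin module is crystalline only if it satisfies a transcendental monodromy condition. The authors of \cite{LLLM} replaced this condition by its leading term, which is algebraic, and proved that the resulting variety still models the potentially crystalline stack of Emerton and Gee \cite{EG}.

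Their proof is indirect. Elkik's approximation theorem embeds each chart of the stack in a chart of the model, and the embedding is shown to be an isomorphism by counting irreducible components. The lower bound in this count uses Taylor--Wiles patching. The upper bound is a unibranch theorem, which is proved in equal characteristic and moved to mixed characteristic by spreading out normalizations. The resulting genericity hypothesis is not explicit. Feng and Le Hung \cite{FL} later obtained explicit bounds for the Breuil--M\'ezard conjecture by working with a weaker comparison, at the level of top-dimensional cycles. We know of no other proof of the full theorem.

\subsection{Main results}

Let $K/\Q_p$ be a finite unramified extension. Let $E/\Q_p$ be a sufficiently large finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Put $\cJ=\Hom_{\Q_p}(K,E)$, and let $T\subset\GL_n$ be the diagonal torus. Fix $h\geq1$. By a \emph{weight} we mean a dominant element of $\Z^n$ with entries in $[0,h]$, or a $\cJ$-tuple of such elements.

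For a weight $\lambda$ and $\ba\in\cO^n$, the local model $M(\lambda,\nabla_\ba)$ is a closed subscheme of the Pappas--Zhu Grassmannian over $\cO$. It is the closure of the locus, in the Schubert cell of $(v+p)^\lambda$ over $E$, where
\begin{equation}\tag{$\star$}\label{eq:star}
v\frac{dA}{dv}A^{-1}+A\,\Diag(\ba)A^{-1}\quad\text{has at most a simple pole at }v=-p.
\end{equation}
For tuples one takes the product over $\cJ$. A tame inertial type $\tau$ with a lowest alcove presentation determines a tuple $\ba_\tau$ (\S\ref{sec:types}). Let $\cX^{\lambda,\tau}$ be the potentially crystalline stack of type $(\lambda,\tau)$. For a set $\Lambda$ of weights, let $\cX^{\Lambda,\tau}$ and $M(\Lambda,\nabla_{\ba_\tau})$ be the scheme-theoretic unions over $\lambda\in\Lambda$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Suppose that $\tau$ is $\max\{2h,h+2\}$-generic.
\begin{enumerate}
\item For every set $\Lambda$ of weights there is a diagram
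\[
\xymatrix@R=1.2pc{&\tld{M}\ar[dl]\ar[dr]&\\ \cX^{\Lambda,\tau}&&M(\Lambda,\nabla_{\ba_\tau})^{\wedge_p}}
\]
whose arrows are torsors for two actions of $T^\cJ$. Here $\wedge_p$ denotes $p$-adic completion.
\item If $\lambda$ is a regular weight and $\rhobar:G_K\to\GL_n(\F)$ is semisimple, then the potentially crystalline lifting ring $R_\rhobar^{\lambda,\tau}$ is a domain or zero.
\end{enumerate}
\end{thm}

To obtain the theorem of \cite{LLLM}, let $\Lambda$ be the set of regular weights $\lambda'\leq\lambda$ and restrict the diagram to the standard charts (Remark \ref{rmk:compare}). Part (2) rests on the following geometric statement.

\begin{thm}[Theorem \ref{thm:unibranch}]\label{thm:intro:unibranch}
Let $\lambda$ be a regular weight and let $p\geq h$. Suppose that $\ba_{j,i}-\ba_{j,k}\not\equiv0,1,\dots,h-1\pmod\varpi$ for all $j\in\cJ$ and $i\neq k$. Then the completed local rings of $M(\lambda,\nabla_\ba)$ at the $T^\cJ$-fixed points of its special fiber are domains.
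\end{thm}

We do not revisit the applications given in \cite{LLLM} to the Breuil--M\'ezard conjecture and to Serre weights.

\subsection{The genericity hypothesis}\label{sec:gen}

Let $\eta=(n-1,\dots,1,0)$. A lowest alcove presentation of $\tau$ is a pair $(s,\mu)\in S_n^\cJ\times(\Z^n)^\cJ$, and we put $\nu_j=\mu_j+\eta$. The presentation is \emph{$m$-generic} if
\begin{equation}\label{eq:deep}
m<\nu_{j,i}-\nu_{j,k}<p-m\qquad(j\in\cJ,\ i<k).
\end{equation}
This forces $p>2m$ when $n\geq2$, and we require $p>2m$ also when $n=1$. In the language of \cite{LLLM}, the condition follows from $P$-genericity of $\mu$ for
\[
P=(2m)!\prod_{i<k}\prod_{|l|\leq m}(X_i-X_k+k-i-l).
\]
This polynomial is a product of linear factors, as conjectured in \cite[\S1.3]{LLLM}, and it does not depend on the ramification of $E$.

It is no restriction to take weights in $[0,h]$. Twisting by a crystalline character, and multiplying by powers of $v+p$, translates $\lambda$ by any central cocharacter on both sides. One may therefore take $h=\max_j(\lambda_{j,1}-\lambda_{j,n})$ whenever this is positive.

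\subsection{The method and its sources}

There are two new steps.

The first is a change of variables that turns the true monodromy condition into \eqref{eq:star} exactly. Let $A$ be the Frobenius matrix of a Breuil--Kisin module $\fM$, and let $\xi$ be the matrix of the Frobenius-equivariant frame of $\varphi^*\fM$. Then $\fM$ is crystalline if and only if $A\xi$ satisfies \eqref{eq:star}. The matrix $\xi$ has denominators. However, only its class modulo $(v+p)^h$ matters, and for generic $\tau$ this class is integral and congruent to $1$ modulo $p$. So $A\mapsto A\xi$ makes sense integrally, and it can be inverted by successive approximation. No components need to be counted, and part (1) of Theorem \ref{thm:intro} becomes independent of the unibranch theorem.

The second step is Lemma \ref{lem:cone}. Replace $-p$ by a variable $t$, but keep the coefficient ring $\cO$. Near a fixed point the model then becomes a cone, whose fiber at $t=1$ is open in a flag variety over $\cO$. Noether normalization makes this fiber finite and flat over an affine space. After rescaling, the tube of the fixed point is the preimage of an open polydisc of radii greater than $1$. Its functions inject into those on the preimage of the closed unit polydisc, and the latter has integral reduction.

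The other ingredients are known, although we prove them in the form we need. The frame $\xi$ comes from Dwork's trick, as used by Kisin \cite{Kis06}. After inverting $p$, the lattice defined by $A\xi$ is the Hodge--Pink structure of Genestier and Lafforgue \cite{GL}, who also develop an integral theory for small weights. In families it gives the period morphism of Pappas and Rapoport \cite{PR}. The $p$-adic smallness of the error in \eqref{eq:star} goes back to \cite{LLLM18}. The description of the monodromy locus by a conjugate of loop rotation is also used by Bartlett, Le Hung and Levin \cite{BLL}. Tubes are used by Gleason and Louren\c{c}o \cite{GlL} to prove that other local models are unibranch, by different methods.

From \cite{LLLM} we take the family over the $t$-line with its contracting actions (\S3.4 there), the dimension bound in the special fiber (Theorem 4.2.4), the straightening of Frobenius conjugation modulo $p$ (Lemma 5.2.2), and the passage from $G_{K_\infty}$ to $G_K$ (\S\S5.4, 5.5 and 7.2, building on \cite{LLLM18}). No result of \cite{LLLM} is assumed. The external inputs are the basic properties of affine Grassmannians (\S\ref{sec:loop}), Fontaine's equivalence (\S\ref{sec:types}), Kisin's classification (Theorem \ref{thm:Kisin}) and the existence of the stacks (Theorem \ref{thm:EG}).

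\subsection{Outline of the paper}

\S\ref{sec:geom} proves Theorem \ref{thm:intro:unibranch}. \S\ref{sec:period} constructs the period map and uses it to put an \'etale $\varphi$-module on $\tld M$. \S\ref{sec:stacks} identifies this family with the potentially crystalline stack. A reader interested only in the local model diagram may skip \S\S\ref{sec:charts}--\ref{sec:unibranch}.

\subsection{Notation}

Let $f=[K:\Q_p]$. We fix $\sigma_0:K\to E$ and identify $\cJ$ with $\Z/f\Z$ by $\sigma_j=\sigma_0\circ\varphi^{-j}$. We write $E'$ for a finite extension of $E$, with ring of integers $\cO'$, and $\F'$ for a finite extension of $\F$. The field $K_\infty$ is obtained by adjoining to $K$ a compatible system of $p$-power roots of $-p$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and inertial types are defined by the covariant functor $D_{\mathrm{pst}}$. These conventions agree with \cite{LLLM}.

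The standard row vectors and matrix units are $\be_k$ and $\be_{ik}$. A permutation matrix $s$ satisfies $s\,\Diag(x)s^{-1}=\Diag(s(x))$. We often write $\ba$ for $\Diag(\ba)$, and we put $\partial=v\frac{d}{dv}$. The symbol $\delta_{i>k}$ is $1$ if $i>k$ and $0$ otherwise, and similarly for other conditions. All test rings are Noetherian.

\section{The geometry of the local models}\label{sec:geom}

In this section we prove the unibranch theorem. We fix $\ba\in\cO^n$, or a $\cJ$-tuple of such vectors, and assume $p\geq h$.

\subsection{Loop groups}\label{sec:loop}

Let $R$ be an $\cO[t]$-algebra and put $\theta=v-t$. Let $\fI(R)\subset M_n(R\ps\theta)$ be the ring of matrices whose entries below the diagonal are divisible by $v$. Put $\cI=\fI^\times$ and
\[
L_h(R)=\{A\in\fI(R)\mid AA^*=A^*A=\theta^h\text{ for some }A^*\in\fI(R)\}.
\]
We use the following standard facts about the Grassmannian of \cite{PZ}. The quotient $\Gr=\cI\backslash L_h$ is a projective $\cO[t]$-scheme, and $L_h\to\Gr$ has sections Zariski locally. If $\fI_i$ denotes the $i$-th row of $\fI$, then
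\begin{equation}\label{eq:embed}
A\longmapsto(\fI_iA/\theta^h\fI_i)_{1\leq i\leq n}
\end{equation}
is a closed immersion of $\Gr$ into the product of the Grassmannians of the free $\cO[t]$-modules $\fI_i/\theta^h\fI_i$. The fiber $\Gr_\F$ at $t=\varpi=0$ is a finite union of Schubert cells $\cI\backslash\cI\tld z\cI$. Here $\tld z$ is a \emph{monomial point}, that is, a permutation matrix times a diagonal matrix of powers of $v$. The monomial points are the fixed points for right translation by $T$. We write $\Gr_\cO$ for the fiber at $t=-p$, and $\Gr_E$ for its generic fiber.

The operator $X\mapsto\theta(\partial X+X\ba)$ preserves $\fI$ and $\theta^h\fI$. Let $\Gr^\nabla\subset\Gr$ be the closed subscheme where it preserves $\fI A$. By the Leibniz rule, this is the condition
\begin{equation}\label{eq:nabla}
\theta\,\big((\partial A)A^{-1}+A\ba A^{-1}\big)\in\fI,
\end{equation}
which on $\Gr_E$ is \eqref{eq:star}.

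\begin{defn}
Let $S^\circ(\lambda)\subset\Gr_E$ be the orbit of $\theta^\lambda$, consisting of the points with elementary divisors $\theta^{\lambda_i}$. The \emph{local model} $M(\lambda,\nabla_\ba)$ is the closure of $S^\circ(\lambda)\cap\Gr^\nabla$ in $\Gr_\cO$. For tuples we take the product over $\cJ$, which is again the closure of its generic fiber.
\end{defn}

Each $w\in\Z^n$ defines an action of $\Gm$ on $\Gr$ by
\begin{equation}\label{eq:action}
\alpha\cdot(t,A(v))=\big(\alpha^nt,\ A(\alpha^{-n}v)\,\alpha^{-w}\big).
\end{equation}
These actions preserve $\Gr^\nabla$.

\subsection{The fibers away from $t=0$}

Let $P_\lambda\backslash\GL_n$ be the flag variety of type $\lambda$ over $\cO$.

\begin{lemma}\label{lem:flag}
There is a closed subscheme $\cF_\lambda\subset\Gr^\nabla[1/t]$, isomorphic to $(P_\lambda\backslash\GL_n)\times\Spec\cO[t^{\pm1}]$ and stable under the actions \eqref{eq:action}, whose fiber in $\Gr_E$ is $S^\circ(\lambda)\cap\Gr^\nabla$. In particular $M(\lambda,\nabla_\ba)$ is reduced, also for tuples.
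\end{lemma}

\begin{proof}
When $t$ is invertible we have $\fI(R)=M_n(R\ps\theta)$. A point of $\Gr$ is then a lattice between $\theta^hR\ps\theta^n$ and $R\ps\theta^n$, spanned by the rows of $A$. So $\GL_n(R[\theta]/\theta^h)$ acts on the right. Put
\[
\Omega=(v/t)^{\ba}=\Diag\big((1+\theta/t)^{\ba_i}\big).
\]
As $p\geq h$, the class of $\Omega$ modulo $\theta^h$ has coefficients in $\cO[t^{\pm1}]$. Let $\cF_\lambda$ be the image of the closed immersion $g\mapsto\theta^\lambda g\,\Omega^{-1}$. It is stable under \eqref{eq:action} because $\Omega$ is diagonal and depends only on $v/t$.

Now let $R$ be an $E[t^{\pm1}]$-algebra. We have $\partial(X\Omega)=(\partial X+X\ba)\Omega$, and $v$ is a unit. Hence $A$ satisfies \eqref{eq:nabla} if and only if the lattice of $A\Omega$ is stable under $\theta\frac{d}{d\theta}$. This means that it has the form $\prod_l\theta^lF_l$ for an increasing filtration $F_\bullet$ of $R^n$ by direct summands. Such a lattice has elementary divisors $\theta^{\lambda_i}$ exactly when it is locally spanned by the rows of some $\theta^\lambda g$. This identifies the fiber in $\Gr_E$. It also shows that $\cF_\lambda[1/p]\subset\Gr^\nabla$, and so $\cF_\lambda\subset\Gr^\nabla$ by flatness.
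\end{proof}

\subsection{Affine charts}\label{sec:charts}

\begin{lemma}\label{lem:chart}
Let $\tld z\in\Gr_\F$ be a monomial point. There are an action \eqref{eq:action} and a stable affine open neighborhood $U_{\tld z}\subset\Gr$ of $\tld z$ whose coordinate ring is generated over $\cO$ by finitely many homogeneous functions of positive degree. These functions vanish at $\tld z$, and $t$ has degree $n$.
\end{lemma}

\begin{proof}
Give the row vector $v^l\be_k$ the weight $nl+w_k$. Choose $w$ so that the $i$-th row of $\tld z$ has weight $i$ for every $i$. At $t=0$ the lattice $\fI_i\tld z$ is then spanned by the monomials of weight at least $i$.

The module $\fI_i/\theta^h\fI_i$ has the $\cO[t]$-basis $v^l\be_k$, where $0\leq l-\delta_{i>k}<h$. Consider the open subset of its Grassmannian consisting of the graphs of linear maps from the span of the basis vectors of weight $\geq i$ to the span of those of weight $<i$. This is an affine space over $\cO[t]$. The coefficient of a basis vector $y$ in the image of a basis vector $x$ has degree $\mathrm{wt}(x)-\mathrm{wt}(y)>0$. Let $U_{\tld z}$ be the preimage under \eqref{eq:embed} of the product of these affine spaces.
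\end{proof}

\subsection{The special fiber}

\begin{lemma}\label{lem:dim}
If $\ba_i-\ba_k\not\equiv0,1,\dots,h-1\pmod\varpi$ for all $i\neq k$, then $\dim\Gr_\F^\nabla\leq n(n-1)/2$.
\end{lemma}

\begin{proof}
Take $w=(1,\dots,n)$ in \eqref{eq:action}. A point $\cI\tld zg$ with $g\in\cI$ is sent to $\cI\tld zg'$, where $g'$ is obtained by multiplying the coefficient of $v^l\be_{ik}$ in $g$ by $\alpha^{i-k-nl}$. The exponent is negative except on constant diagonal terms. So the cell of $\tld z$ contracts to $\tld z$ as $\alpha\to\infty$, and every component of its intersection with $\Gr^\nabla$ contains $\tld z$. It is enough to bound the tangent space of this intersection at $\tld z$.

The $(i,k)$ entry of $\fI'=\tld z^{-1}\fI\tld z$ is $v^{n_{ik}}\F\ps v$, where $n_{ii}=0$ and $n_{ik}+n_{ki}=1$ for $i\neq k$. We have $n_{ik}\leq h+1$ because $v^h\fI\subset\fI'$. A tangent vector to the cell is uniquely of the form $\tld z(1+\epsilon X)$ with
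\[
X=\sum_{i\neq k}\ \sum_{\delta_{i>k}\leq l<n_{ik}}x_{ikl}\,v^l\be_{ik}.
\]
Condition \eqref{eq:nabla} says that $v(\partial X+[X,\ba])\in\fI'$. In coordinates,
\[
(l+\ba_k-\ba_i)\,x_{ikl}=0\qquad\text{for }l\leq n_{ik}-2.
\]
Here $0\leq l\leq h-1$, so these $x_{ikl}$ vanish. The entry $(i,k)$ therefore contributes at most one parameter, and none unless $n_{ik}>\delta_{i>k}$. This inequality cannot hold for both $(i,k)$ and $(k,i)$.
\end{proof}

\subsection{Unibranch points}\label{sec:unibranch}

\begin{lemma}\label{lem:cone}
Let $C$ be a graded $\cO$-algebra generated by finitely many homogeneous elements of positive degree. Let $t\in C$ be homogeneous of degree $n>0$, and let $\widehat C$ be the completion of $C$ at $(\varpi,C_{>0})$. Suppose that
\begin{enumerate}
\item $V=C/(t-1)$ is smooth over $\cO$ of pure relative dimension $d$, and $V/\varpi$ is geometrically integral or zero;
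\item $\dim C/(\varpi,t)\leq d$.
\end{enumerate}
Then $Q=\big(\widehat C/(t+p)\big)[1/p]$ is a domain or zero.
\end{lemma}

\begin{proof}
The hypotheses survive a finite extension of $\cO$, so we may assume that $-p=c^n$ with $c\in\varpi\cO$. By (2), there are homogeneous $y_1,\dots,y_d\in C$ of positive degrees $n_1,\dots,n_d$ such that $C/(\varpi,t,y)$ is finite-dimensional. By Nakayama's lemma $C/(t,y)$ vanishes in large degrees, so $C$ is finite over the polynomial ring $\cO[t,y]$. Hence
\[
\widehat C=C\otimes_{\cO[t,y]}\cO\ps{t,y},
\]
and $V$ is finite over $\cO[y]$. A finite morphism between smooth $\cO$-schemes of the same pure relative dimension is flat. So $V$ is flat over $\cO[y]$.

The automorphism $x\mapsto c^{\deg x}x$ of $C[1/p]$ sends $t+p$ to $-p(t-1)$ and $y_i$ to $c^{n_i}y_i$. It gives the isomorphism in
\[
Q\cong V\otimes_{\cO[y]}\cO\ps{c^{n_1}y_1,\dots,c^{n_d}y_d}[1/p]
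\ \hookrightarrow\ V\otimes_{\cO[y]}\cO\langle y\rangle[1/p]=V^{\wedge_p}[1/p].
\]
Here $\cO\langle y\rangle=\cO[y]^{\wedge_p}$ contains every power series in the $c^{n_i}y_i$, and the arrow is injective by flatness. Finally $V^{\wedge_p}$ is $\varpi$-torsion free and $\varpi$-adically separated, and its reduction is a domain or zero. So it is itself a domain or zero.
\end{proof}

\begin{thm}\label{thm:unibranch}
Let $\lambda=(\lambda_j)_{j\in\cJ}$ be a regular weight, and suppose that every $\ba_j$ satisfies the hypothesis of Lemma \ref{lem:dim}. Then the completed local ring of $M=M(\lambda,\nabla_\ba)$ at any monomial point $\tld z\in M_\F$ is a domain.
\end{thm}

\begin{proof}
Let $\ovl\cF$ be the closure of $\prod_j\cF_{\lambda_j}$ in $\Gr^\cJ$, the products being over $\cO[t]$. Write $\ovl\cF\cap\prod_jU_{\tld z_j}=\Spec C$. By Lemmas \ref{lem:flag} and \ref{lem:chart}, the ring $C$ is graded as in Lemma \ref{lem:cone}, and $\tld z$ is the point $(\varpi,C_{>0})$.

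The scheme $\Spec C/(t-1)$ is open in $\prod_jP_{\lambda_j}\backslash\GL_n$. Since $\lambda$ is regular, hypothesis (1) holds with $d=fn(n-1)/2$. Hypothesis (2) follows from Lemma \ref{lem:dim}, because $\ovl\cF$ satisfies the closed condition \eqref{eq:nabla} in each factor.

Near $\tld z$, the coordinate ring of $M$ is the quotient of $C/(t+p)$ by its $p$-power torsion. So $\widehat\cO_{M,\tld z}$ is a nonzero subring of $Q$.
\end{proof}

\begin{rmk}
Regularity was used only to verify (2). For an arbitrary weight $\lambda_j$, form the closure of $\cF_{\lambda_j}$ over $\Z[1/h!][\ba][t]$, with $\ba$ a vector of indeterminates. Over $\Q(\ba)$ it is integral, so its fiber at $t=0$ has dimension at most $\dim P_{\lambda_j}\backslash\GL_n$. By semicontinuity of fiber dimension, this bound holds wherever some nonzero polynomial in $\ba$ is invertible. The same proof then gives \cite[Theorem 1.4.2]{LLLM} for irregular weights too. We will not need this.
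\end{rmk}

\section{\'Etale $\varphi$-modules and the period map}\label{sec:period}

From now on $t=-p$, so that $\theta=v+p$, and all test rings $R$ are $p$-adically complete $\cO$-algebras. Thus $R\ps\theta=R\ps v$, and this ring has the $R$-linear Frobenius $\varphi(v)=v^p$. We put $m=\max\{2h,h+2\}$ and fix an $m$-generic pair $(s,\mu)$.

Let $\fN\subset\fI$ be the two-sided ideal of matrices that are strictly upper triangular modulo $v$. It is free over $R\ps v$ with basis $v^{\delta_{i\geq k}}\be_{ik}$, and it is topologically nilpotent. Every $X\in\fI$ is congruent modulo $\fN$ to a unique constant diagonal matrix $\ovl X$. We put $\cI_1=1+\fN$, so that $\cI=\cI_1\rtimes T$.

\subsection{Tame types and Frobenius matrices}\label{sec:types}

Let $r$ be the order of $s_0s_1\cdots s_{f-1}$, let $K'/K$ be unramified of degree $r$, and put $e=p^{fr}-1$. Let $L'=K'(\pi)$ with $\pi^e=-p$. Extend $\sigma_0$ to $K'$, and define $\sigma_j=\sigma_0\circ\varphi^{-j}$ for $j\in\Z/fr\Z$. Let $\omega_j$ be the character $g\mapsto\sigma_j(g\pi/\pi)$ of $I_K$, so that $\omega_{j-1}=\omega_j^p$.

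Define $\ba=\ba_\tau\in(\Z_p^n)^\cJ$ as the unique solution of
\[
s_j(\ba_j)=\nu_j+p\,\ba_{j-1}.
\]
Then $\ba_j\equiv s_j^{-1}(\nu_j)\pmod p$, so $\ba_j$ satisfies the hypothesis of Lemma \ref{lem:dim}. Iterating the recursion $fr$ times shows that $b_j=-e\,\ba_j$ lies in $\Z^n$. We have
\begin{equation}\label{eq:b}
p\,b_{j-1}=e\,\nu_j+s_j(b_j),\qquad 0<b_{j,i}-b_{j,k}<e\quad(i<k).
\end{equation}
To see the inequalities, let $\beta$ be the largest of the numbers $|b_{j,i}-b_{j,k}|$. The equation and \eqref{eq:deep} give $p\beta\leq e(p-m-1)+\beta$, so $\beta<e$. The equation then gives positivity.

The type presented by $(s,\mu)$ is $\tau=\bigoplus_i\omega_j^{b_{j,i}}$, which is independent of $j$ by \eqref{eq:b}. These $\tau$ and $\ba_\tau$ are those of \cite[\S\S5.1, 7.3]{LLLM}, where $b_j$ is written $(s'_{\mathrm{or},j})^{-1}(\ba'^{(j)})$.

Put $z_j=s_j^{-1}v^{\nu_j}$ and $\phi_j(X)=z_j\varphi(X)z_j^{-1}$. For a tuple $X=(X_j)$ put $\phi(X)_j=\phi_j(X_{j-1})$. Up to a permutation, $\phi_j$ sends $v^l\be_{ik}$ to $v^{pl+\nu_{j,i}-\nu_{j,k}}\be_{ik}$. So \eqref{eq:deep} gives two estimates, the second for $X\in M_n(R\ls v)$:
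\begin{gather}
\phi_j(\fN)\subset v^{m+1}M_n(R\ps v)\subset v^m\fN,\label{eq:contract}\\
X\notin\fI\ \Longrightarrow\ \phi_j(X)\text{ has a pole of order at least }m+1\text{ at }v=0.\label{eq:expand}
\end{gather}
In particular $\phi$ is a ring endomorphism of $\fI^\cJ$, and $\cI^\cJ$ acts on $L_h^\cJ$ by
\[
g*A=gA\,\phi(g)^{-1}.
\]

Let $\cR$ be the stack of rank $n$ \'etale $\varphi$-modules over the $p$-adic completion of $(\cO_K\otimes_{\Z_p}R)\ls v$. Such a module is the sum of its components $\cM_j$ for $j\in\cJ$. For $A\in L_h(R)^\cJ$, let $\cM(A)\in\cR(R)$ be the module with bases $\bff_j$ of $\cM_j$ such that
\[
\varphi(\bff_{j-1})=\bff_jA_jz_j.
\]
A homomorphism $\cM(A)\to\cM(A')$ is a tuple of matrices $X$ with $XA=A'\phi(X)$. In particular $g\in\cI(R)^\cJ$ defines an isomorphism $\cM(A)\to\cM(g*A)$.

When $R$ is a finite $\cO$-algebra, Fontaine's functor \cite{Fon} is an exact tensor anti-equivalence from \'etale $\varphi$-modules to representations of $G_{K_\infty}$. We write $\bV(A)$ for the representation attached to $\cM(A)$. In characteristic $p$, multiplying the Frobenius by $v$ twists the representation by $\varepsilon$.

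\subsection{The period map}

In this subsection $R$ is $\cO$-flat, and we omit the exponent $\cJ$ from $\fN^\cJ$. Let
\[
S=R[v/p]^{\wedge_p}=R[\theta/p]^{\wedge_p}.
\]
This ring contains $R\ps v$, is stable under $\varphi$, and embeds in both $R[1/p]\ps v$ and $R[1/p]\ps\theta$. Put $\fN_S=S\otimes_{R\ps v}\fN$. Since $v\in pS$, \eqref{eq:contract} gives
\begin{equation}\label{eq:contractS}
\phi(\fN_S)\subset p^m\fN_S.
\end{equation}
For $A\in L_h(R)^\cJ$ we have $\ovl A\,\ovl{A^*}=p^h$, so $p^h\ovl A^{-1}$ is integral.

\begin{lemma}\label{lem:xi}
For $A\in L_h(R)^\cJ$ there is a unique $\xi=\xi(A)\in1+\fN_S[1/p]$ such that
\begin{equation}\label{eq:xi}
\xi=\phi\big(A\,\xi\,\ovl A^{-1}\big).
\end{equation}
It has the following properties.
\begin{enumerate}
\item $\xi(A)\in1+p^{m-h}\fN_S$.
\item If $A'\in L_h(R)^\cJ$ and $A'-A\in p^l\fN$, then $\xi(A')-\xi(A)\in p^{l+m-h}\fN_S$.
\item $\xi(g*A)=\phi(g)\,\xi(A)\,\phi(\ovl g)^{-1}$ for $g\in\cI(R)^\cJ$.
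\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:contractS}, the additive map $\Phi(X)=\phi(AX\ovl A^{-1})$ sends $\fN_S$ into $p^{m-h}\fN_S$. So $1-\Phi$ is bijective on $\fN_S$ and on $\fN_S[1/p]$. Equation \eqref{eq:xi} reads
\[
(1-\Phi)(\xi-1)=\phi\big((A-\ovl A)\ovl A^{-1}\big)\in p^{m-h}\fN_S.
\]
This gives existence, uniqueness and (1). In (2) we have $\ovl{A'}=\ovl A$, and so
\[
(1-\Phi)\big(\xi(A')-\xi(A)\big)=\phi\big((A'-A)\,\xi(A')\,\ovl A^{-1}\big)\in p^{l+m-h}\fN_S.
\]
For (3), note that $\ovl{g*A}=\ovl g\,\ovl A\,\phi(\ovl g)^{-1}$. The right side of (3) therefore satisfies \eqref{eq:xi} for $g*A$.
\end{proof}

For $x=\sum_ic_i\theta^i\in S[1/p]$, write
\[
x=[x]+\theta^hq(x),\qquad[x]=\sum_{i<h}c_i\theta^i.
\]
Then $[p^{h-1}S]\subset R[v]$. If $\fa$ is the ideal $(p,v)=(p,\theta)$ of $R\ps v$, then $q$ preserves $R\ps v$ and sends $\fa^{l+h}$ into $\fa^l$. We apply $[\,\cdot\,]$ and $q$ to elements of $\fN_S[1/p]$ through their coordinates in the basis $v^{\delta_{i\geq k}}\be_{ik}$.

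\begin{defn}
Put $\xi^\flat(A)=1+[\xi(A)-1]$. This lies in $1+p^{m-2h+1}\fN\subset1+p\fN$. The \emph{period map} is
\[
\Pi:L_h(R)^\cJ\to L_h(R)^\cJ,\qquad\Pi(A)=A\,\xi^\flat(A).
\]
It commutes with homomorphisms between flat test rings.
\end{defn}

\begin{prop}\label{prop:period}
\begin{enumerate}
\item The map $\Pi$ is bijective and congruent to the identity modulo $p$. It satisfies $\Pi(D*A)=D*\Pi(A)$ for $D\in T(R)^\cJ$.
\item For each $A$, the map $g\mapsto\Pi(g*A)\,\Pi(A)^{-1}$ is a bijection of $\cI_1(R)^\cJ$ onto itself.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The preimages of $B$ are the tuples $B\kappa^{-1}$, where $\kappa\in1+p\fN$ satisfies $\kappa=\xi^\flat(B\kappa^{-1})$. If $\kappa$ changes by an element of $p^l\fN$, then by Lemma \ref{lem:xi}(2) the right side changes by an element of $p^{l+m-2h+1}\fN\subset p^{l+1}\fN$. So there is exactly one solution. Equivariance follows from Lemma \ref{lem:xi}(3), since $[\,\cdot\,]$ commutes with conjugation by constant diagonal matrices.

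(2) Write $\xi^\flat=\xi^\flat(A)$ and $B=\Pi(A)$. We have $\xi(A)\equiv\xi^\flat$ modulo $\theta^h\fN_S[1/p]$, so Lemma \ref{lem:xi}(3) gives
\[
\xi^\flat(g*A)=1+[\phi(g)\xi^\flat-1]=\phi(g)\xi^\flat-\theta^hq\big(\phi(g)\xi^\flat-1\big).
\]
Since $\theta^h=B^*B$, it follows that $\Pi(g*A)=g\,c(g)B$, where
\[
c(g)=1-A\,\phi(g)^{-1}\,q\big(\phi(g)\xi^\flat-1\big)\,B^*\ \in\ \cI_1(R)^\cJ.
\]
If $g$ changes by an element of $\fa^l\fN$, then $\phi(g)^{\pm1}$ changes by an element of $\fa^{l+m}\fN$, by \eqref{eq:contract}. Hence $c(g)$ changes by an element of $\fa^{l+m-h}\fN\subset\fa^{l+1}\fN$. As $\fN$ is $\fa$-adically complete, the equation $g=x\,c(g)^{-1}$ has exactly one solution for each $x\in\cI_1(R)^\cJ$.
\end{proof}

Now fix a set $\Lambda$ of weights and put $M=M(\Lambda,\nabla_{\ba_\tau})\subset\Gr_\cO^\cJ$. Let $\tld M\to M^{\wedge_p}$ be the restriction of the $T^\cJ$-torsor $(\cI_1\backslash L_h)^\cJ\to(\cI\backslash L_h)^\cJ$. Since $M$ is stable under right translation by $T^\cJ$, the formal scheme $\tld M$ has a second action,
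\[
D\cdot\cI_1B=\cI_1(D*B).
\]
We write $[\tld M/T^\cJ]$ for the quotient stack by this second action.

Proposition \ref{prop:period} says that $A\mapsto\cI_1\Pi(A)$ and $g\mapsto\ovl g$ define an equivalence of action groupoids
\[
\big[L_h(R)^\cJ/\cI(R)^\cJ\big]\ \xrightarrow{\ \sim\ }\ \big[(\cI_1(R)\backslash L_h(R))^\cJ/T(R)^\cJ\big],
\]
natural in the flat ring $R$. Compose its inverse with $A\mapsto\cM(A)$. The formal scheme $\tld M$ and its products with copies of $T^\cJ$ are flat, and points of $\tld M$ lift to $L_h^\cJ$ Zariski locally. So by gluing we get a $T^\cJ$-equivariant \'etale $\varphi$-module on $\tld M$, that is, a morphism
\begin{equation}\label{eq:iota}
\iota:[\tld M/T^\cJ]\longrightarrow\cR,\qquad\cI_1B\longmapsto\cM(\Pi^{-1}(B)).
\end{equation}

\subsection{Rigidity in characteristic $p$}

In this subsection $R$ is a finite local $\F$-algebra, so that $\theta=v$. By \eqref{eq:contract} we have $A_j\phi_j(\cI_1)A_j^{-1}\subset1+v^{m-h}\fN$ for $A_j\in L_h(R)$. Hence
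\begin{equation}\label{eq:coset}
g'A_j\,\phi_j(g)^{-1}\in\cI_1A_j\qquad\text{for all }g,g'\in\cI_1(R).
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $A,A'\in L_h(R)^\cJ$ and $c\in\{1,v\}$. Let $(X_j)_{j\in\Z}$ be a periodic sequence in $M_n(R\ls v)$ with $X_jA_j=c\,A'_j\phi_j(X_{j-1})$. Then all $X_j$ lie in $\fI$. If they all lie in $\fN$, they are zero.
\end{lemma}

\begin{proof}
Let $l\geq0$ be minimal such that $v^lX_j\in\fI$ for all $j$. The equation shows that $\phi_j(X_{j-1})$ has a pole of order at most $l+h+1$. If $l\geq1$, choose $j$ with $v^{l-1}X_{j-1}\notin\fI$. By \eqref{eq:expand}, the pole has order at least $p(l-1)+m+1\geq l+m$. This contradicts $m\geq h+2$.

If all $X_j$ lie in $v^l\fN$, then the equation and \eqref{eq:contract} put them in $v^{pl+m-h}\fN\subset v^{l+1}\fN$. The second claim follows by induction.
\end{proof}

\begin{lemma}\label{lem:ff}
The morphism $\iota$ is fully faithful on $R$-points.
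\end{lemma}

\begin{proof}
As $R$ is local, the source is the action groupoid of $T(R)^\cJ$ on $\tld M(R)$. Let $x,x'\in\tld M(R)$. Since $\Pi$ is the identity modulo $p$, we have $\iota(x)=\cM(A)$ and $\iota(x')=\cM(A')$ with $x=\cI_1A$ and $x'=\cI_1A'$. By construction, an arrow $D:x\to x'$ goes to an element $\iota(D)\in\cI(R)^\cJ$ with $\ovl{\iota(D)}=D$. So $\iota$ is faithful.

Let $g:\cM(A)\to\cM(A')$ be an isomorphism. Lemma \ref{lem:rigid}, applied to $g$ and $g^{-1}$, shows that $g\in\cI(R)^\cJ$. Thus $A'=g*A$, and \eqref{eq:coset} gives $x'=\ovl g\cdot x$. The homomorphism $g-\iota(\ovl g)$ has components in $\fN$, so it is zero by Lemma \ref{lem:rigid}.
\end{proof}

\begin{lemma}\label{lem:ss}
Let $A\in L_h(\F')^\cJ$, and let $\rhobar$ be the semisimplification of $\bV(A)$.
\begin{enumerate}
\item $\Hom_{G_{K_\infty}}(\rhobar\otimes\varepsilon,\rhobar)=0$.
\item If $\bV(A)$ is the restriction of a semisimple representation of $G_K$, then each $\cI A_j\in\Gr_\F$ is a monomial point.
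\end{enumerate}
\end{lemma}

\begin{proof}
(1) A composition series of $\cM(A)$ gives a flag in each $\cM_j$. By the Iwasawa and Bruhat decompositions, every $\cI(\F')$-orbit of flags in $\F'\ls v^n$ contains a coordinate flag. So after replacing $A$ by some $g*A$, each step of the series is spanned by basis vectors. Passing to the associated graded module now replaces some entries of $A_j$ and of $A_j^{-1}$ by zero. This preserves $L_h$, so we may assume that $\bV(A)=\rhobar$.

A map $\rhobar\otimes\varepsilon\to\rhobar$ corresponds to a solution of $XA=vA\phi(X)$. By Lemma \ref{lem:rigid}, $X_j\in\fI$. Since $X_j$ is conjugate to $v\varphi(X_{j-1})$, its characteristic polynomial is $x^n$ modulo $v$. So $X_j\in\fN$, and $X=0$ by Lemma \ref{lem:rigid}.

(2) We may enlarge $\F'$. A semisimple representation is tame, so it becomes a sum of $n$ characters over some unramified extension of $K$. Over this extension the \'etale $\varphi$-module has the same matrices $A_jz_j$, repeated with a longer period. The $n$ projectors give periodic sequences $\epsilon^{(1)},\dots,\epsilon^{(n)}$ as in Lemma \ref{lem:rigid}, with $A'=A$ and $c=1$.

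For each $j$, the $\epsilon_j^{(i)}$ are therefore $n$ nonzero orthogonal idempotents in $\fI$. As $\fN$ contains no nonzero idempotent, the $\ovl{\epsilon}{}^{(i)}_j$ are the matrices $\be_{kk}$ in some order. Put $g_j=\sum_i\ovl\epsilon{}_j^{(i)}\epsilon_j^{(i)}\in\cI_1$. Then $g_j\epsilon_j^{(i)}g_j^{-1}=\ovl\epsilon{}_j^{(i)}$, and so $A'_j=g_jA_j\phi_j(g_{j-1})^{-1}$ satisfies
\[
\ovl\epsilon{}_j^{(i)}A'_j=A'_j\,\phi_j\big(\ovl\epsilon{}_{j-1}^{(i)}\big)\qquad(1\leq i\leq n).
\]
Thus $A'_j$ has exactly one nonzero entry in each row and column. By \eqref{eq:coset}, $\cI A_j=\cI A'_j$.
\end{proof}

\section{Monodromy and the local model diagram}\label{sec:stacks}

In this section we show that $\iota$ identifies $[\tld M/T^\cJ]$ with $\cX^{\Lambda,\tau}$. We need $p$-adic Hodge theory only for individual lattices, and not in families.

\subsection{Restriction to $G_{K_\infty}$}

The group $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. So in characteristic $p$, restriction preserves irreducibility and is fully faithful on semisimple representations.

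\begin{lemma}\label{lem:restrict}
Let $R$ be a local ring of finite cardinality with residue field $\F'$. Let $\rhobar$ be a semisimple $\F'$-representation of $G_K$ with $\Hom_{G_K}(\rhobar\otimes\varepsilon,\rhobar)=0$. Let $V$ and $W$ be finite continuous $R[G_K]$-modules whose Jordan--H\"older factors all occur in $\rhobar$.
\begin{enumerate}
\item Every $R[G_{K_\infty}]$-linear map $V\to W$ is $G_K$-equivariant.
\item Every $R[G_{K_\infty}]$-submodule of $W$ is $G_K$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first show that $N=\Hom_R(V,W)$ has no $\Z_p[G_K]$-subquotient $\F_p(\varepsilon)$. Otherwise $\Hom_{\F'}(\rhobar\otimes\varepsilon,\rhobar)$ has a trivial subquotient. So do its inertia invariants, because inertia acts through a group of order prime to $p$. Frobenius then has a nonzero fixed vector on these invariants, contrary to the hypothesis.

Since $p$ is odd, the Galois group of $K_\infty(\mu_{p^\infty})/K$ is $\Z_p(1)\rtimes\Z_p^\times$, and the image of $G_{K_\infty}$ is the second factor. Let $\gamma$ generate the first factor. If $x\in N$ is fixed by $G_{K_\infty}$, then $G_K$ acts on the orbit of $x$ through this group. Put $y=(\gamma-1)x$ and $N'=\Z_p[\gamma]y$. For $g\in G_{K_\infty}$ we have
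\[
gy=(\gamma^{\varepsilon(g)}-1)x\equiv\varepsilon(g)y\pmod{(\gamma-1)N'}.
\]
So $N'$ is $G_K$-stable. If $y\neq0$, Nakayama's lemma gives $N'/(p,\gamma-1)N'\cong\F_p(\varepsilon)$. Hence $y=0$, and $x$ is fixed by $G_K$.

(2) A simple $R[G_{K_\infty}]$-submodule of the given submodule is isomorphic to the restriction of a Jordan--H\"older factor of $W$. By (1) it is $G_K$-stable. Divide by it and use induction on the length.
\end{proof}

\subsection{The monodromy condition}

Put $\fS=\cO_{K'}\ps u$ with $u^e=v$, so that $\theta$ is the Eisenstein polynomial of $\pi$. The field $L'_\infty=L'K_\infty$ is generated over $L'$ by compatible $p$-power roots of $\pi$. The group $\Delta=\mathrm{Gal}(L'/K)=\mathrm{Gal}(L'_\infty/K_\infty)$ acts on $\fS$, with $g(u)=(g\pi/\pi)u$.

A \emph{Breuil--Kisin module} is a finite free $\fS$-module $\fM$ with a map $\varphi^*\fM\to\fM$ whose cokernel is killed by a power of $\theta$. It has \emph{height $\leq h$} if $\theta^h$ suffices. Let $\fM^{\mathrm{rig}}$ be its pullback to the open unit disc, and let $V(\fM)$ be the $\Q_p$-representation of $G_{L'_\infty}$ attached to it by Fontaine's contravariant functor.

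\begin{thm}[{Kisin \cite[1.2.6--1.2.8, 1.3.15, 2.1.5, 2.1.12--2.1.15]{Kis06}}]\label{thm:Kisin}\leavevmode
\begin{enumerate}
\item There is a unique $\varphi$-equivariant section $(\fM/u)[1/p]\to\fM^{\mathrm{rig}}$. It trivializes $\fM^{\mathrm{rig}}$ away from the zeros of the $\varphi^i(\theta)$, $i\geq0$. Let $\nabla$ be the meromorphic connection for which it is horizontal.
\item $V(\fM)$ extends to a crystalline representation $V$ of $G_{L'}$ if and only if $\nabla$ has at most simple poles. In that case $D_{\mathrm{cris}}(V^\vee)=(\fM/u)[1/p]$ canonically. The Hodge filtration is the filtration of $(\varphi^*\fM/\theta)[1/p]$ induced by the preimages of the $\theta^i\fM$.
\item The \'etale $\varphi$-module of a lattice in a crystalline representation of $G_{L'}$ with Hodge--Tate weights in $[0,h]$ is the scalar extension of a unique Breuil--Kisin submodule, and this has height $\leq h$.
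\item Restriction to $G_{L'_\infty}$ is fully faithful on crystalline representations of $G_{L'}$.
\end{enumerate}
\end{thm}

These constructions are functorial, so they respect coefficients and descent data for $\Delta$.

\begin{prop}\label{prop:points}
Let $\lambda$ be a weight, and let $V_0$ be a representation of $G_{K_\infty}$ on a free $\cO'$-module of rank $n$. The following are equivalent.
\begin{enumerate}
\item $V_0$ extends to a $G_K$-lattice in a potentially crystalline representation of type $(\lambda,\tau)$.
\item $V_0\cong\bV(A)$ for some $A\in L_h(\cO')^\cJ$ with $\cI\,\Pi(A)\in M(\lambda,\nabla_{\ba_\tau})(\cO')$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: descent data.} Let $\cM$ be the \'etale $\varphi$-module of $V_0$. That of $V_0|_{G_{L'_\infty}}$ has components $\cM_j[u]$ for $j\in\Z/fr\Z$, where $\cM_j$ depends only on $j$ modulo $f$. Inertia fixes $\cM_j$ and acts on $u$ by $\omega_j$. The Frobenius element of $\Delta$ that fixes $\pi$ permutes the copies of each $\cM_j[u]$ transitively.

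Let $\bff_j$ be bases of the $\cM_j$ for $j\in\cJ$, and write $\varphi(\bff_{j-1})=\bff_jA_jz_j$. Let $\fM$ be the $\Delta$-stable module whose components are the $\cO'\ps u$-spans of $\beta_j=\bff_ju^{-b_j}$. Inertia acts on each component of $\fM/u$ by $\tau^\vee$. By \eqref{eq:b},
\begin{equation}\label{eq:C}
\varphi(\beta_{j-1})=\beta_j\,u^{b_j}A_ju^{-b_j}\,s_j^{-1}.
\end{equation}
The inequalities in \eqref{eq:b} show that a matrix $X$ of series in $v$ lies in $\fI$ if and only if $u^{b_j}Xu^{-b_j}$ has entries in $\cO'\ps u$. So $\fM$ is a Breuil--Kisin module of height $\leq h$ if and only if $A\in L_h(\cO')^\cJ$.

If (1) holds, the module given by Theorem \ref{thm:Kisin}(3) has this form. Indeed, it is stable under $\cO'$ and $\Delta$ by uniqueness. Its components have depth $2$, so they are free over $\cO'\ps u$. Inertia acts on their reductions modulo $u$ by $\tau^\vee$, through a group of order prime to $p$. For $0\leq j<f$ we can therefore choose a basis $\beta_j$ of eigenvectors with characters $\omega_j^{-b_{j,i}}$. Then $\bff_j=\beta_ju^{b_j}$ is invariant, so it is a basis of $\cM_j$.

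We may thus assume that $V_0=\bV(A)$ with $A\in L_h(\cO')^\cJ$. We must show that (1) holds if and only if $\cI\,\Pi(A)$ lies in $M(\lambda,\nabla_{\ba_\tau})$.

\emph{Step 2: the connection.} Let $\xi=\xi(A)$. Put $B=A\xi$ and $\zeta=B\ovl A^{-1}\in1+\fN_S[1/p]$, so that $\phi(\zeta)=\xi$. The frames
\[
\mathbf d_j=\bff_j\,\zeta_j\,u^{-b_j}=\beta_j\,u^{b_j}\zeta_ju^{-b_j}
\]
are congruent to $\beta_j$ modulo $u$, and
\[
\varphi(\mathbf d_{j-1})=\bff_jA_j\xi_j\,z_ju^{-pb_{j-1}}=\bff_jB_j\,u^{-b_j}s_j^{-1}=\mathbf d_j\,\ovl A_js_j^{-1}.
\]
So they define a $\varphi$-equivariant section over $E'\ps u$. Such a section is unique already over $E'\ps u$, because the difference of two of them is divisible by $u^{p^i}$ for every $i$. Hence it is the section of Theorem \ref{thm:Kisin}(1).

We have $\bff_j=\mathbf d_j\Psi_j^{-1}$ with $\Psi_j=B_j\ovl A_j^{-1}u^{-b_j}$, and $\partial(u^{-b_j})=\ba_ju^{-b_j}$. The matrix of $\nabla_\partial$ in the basis $\bff_j$ is therefore
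\[
-(\partial\Psi_j)\Psi_j^{-1}=-\big((\partial B_j)B_j^{-1}+B_j\ba_jB_j^{-1}\big).
\]
Near $\theta=0$ the function $u$ is a unit, so $\bff_j$ is a basis of $\fM^{\mathrm{rig}}$ there. Thus $\nabla$ has at most simple poles along $\theta=0$ if and only if every $B_j$ satisfies \eqref{eq:star}. The map $\varphi^*\fM^{\mathrm{rig}}\to\fM^{\mathrm{rig}}$ is horizontal and is an isomorphism away from $\theta=0$. So simple poles along $\theta=0$ imply simple poles along every $\varphi^i(\theta)=0$, by induction on $i$.

The matrices $\xi_j$ and $\xi_j^\flat$ lie in $\GL_n(E'\ps\theta)$ and agree modulo $\theta^h$. Hence $B_j$ and $\Pi(A)_j$ define the same point of $\Gr_E(E')$, and it has the elementary divisors of $A_j$. By Theorem \ref{thm:Kisin}(2) and \eqref{eq:C}, these elementary divisors give the $\sigma_j$-labeled Hodge--Tate weights in the crystalline case. We conclude that
\begin{equation}\label{eq:crit}
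\begin{gathered}
\cI\,\Pi(A)\in M(\lambda,\nabla_{\ba_\tau})(\cO')\text{ if and only if }V_0[1/p]|_{G_{L'_\infty}}\text{ extends to}\\
\text{a crystalline representation of }G_{L'}\text{ with weights }\lambda.
\end{gathered}
\end{equation}
In particular (1) implies (2).

\emph{Step 3: extension to $G_K$.} Suppose that the conditions in \eqref{eq:crit} hold, and let $\rho'$ be the crystalline action on $V=V_0[1/p]$. It is $E'$-linear by Theorem \ref{thm:Kisin}(4). For $g\in G_{K_\infty}$, the crystalline representations $x\mapsto g\rho'(x)g^{-1}$ and $x\mapsto\rho'(gxg^{-1})$ agree on $G_{L'_\infty}$, so they are equal. The two actions therefore combine to an action of $G_K=G_{L'}G_{K_\infty}$. It is potentially crystalline with weights $\lambda$. Its type is $\tau$, since inertia acts on $\fM/u$ by $\tau^\vee$.

It remains to show that $V_0$ is $G_K$-stable. Choose a $G_K$-stable $\cO'$-lattice $V_1$ and $l\geq1$ with $p^lV_1\subset V_0\subset V_1$. The reductions of $V_0$ and $V_1$ have the same semisimplification over $G_{K_\infty}$. By Lemma \ref{lem:ss}(1), we may apply Lemma \ref{lem:restrict}(2) to $V_0/p^lV_1\subset V_1/p^lV_1$.
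\end{proof}

\subsection{Proof of the main theorem}

We use the following facts about the stacks.

\begin{thm}[{\cite[\S\S3.6, 3.7, 4.8]{EG}, \cite[Proposition 5.4.8]{EG21}, \cite[Theorem 3.3.8]{Kis08}}]\label{thm:EG}\leavevmode
\begin{enumerate}
\item The stack $\cR$ is limit preserving, and its diagonal is representable and of finite presentation.
\item The points of the Emerton--Gee stack $\cX_n$ over a finite local $\cO$-algebra are the rank $n$ representations of $G_K$. There is a morphism $\cX_n\to\cR$ given on such points by restriction to $G_{K_\infty}$.
\item The closed substack $\cX^{\lambda,\tau}\subset\cX_n$ is a $p$-adic formal algebraic stack, flat and topologically of finite type over $\cO$. Its $\cO'$-points are the lattices in potentially crystalline representations of type $(\lambda,\tau)$. The ring $R_\rhobar^{\lambda,\tau}$ is a versal ring at $\rhobar$, and it is reduced.
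\end{enumerate}
\end{thm}

In (2) we have composed the morphism of \cite{EG} with duality, to match our contravariant convention.

\begin{lemma}\label{lem:compare}
Let $\cX_1$ and $\cX_2$ be $p$-adic formal algebraic stacks, flat and topologically of finite type over $\cO$, with reduced versal rings. Suppose given morphisms $\cX_i\to\cR$ that are fully faithful on points over finite local $\F$-algebras, and that have the same essential image on $\cO'$-points for every $\cO'$. Then $\cX_1\cong\cX_2$ over $\cR$.
\end{lemma}

\begin{proof}
A morphism of finite type algebraic spaces over $\F$ that is bijective on points over finite local algebras is \'etale, radicial and surjective, so it is an isomorphism. Applying this to $\mathrm{Isom}$ spaces shows that the maps $\cX_{i,\F}\to\cR_\F$ are monomorphisms.

We show that $\cX_1\times_\cR\cX_2\to\cX_1$ is an isomorphism, which suffices by symmetry. Let $Z\to\Spf B$ be its pullback to a smooth chart. Modulo each power of $\varpi$, $Z$ is an algebraic stack of finite type, by Theorem \ref{thm:EG}(1). The map $Z_\F\to\Spec B/\varpi$ is a monomorphism of finite type, so $Z_\F$ is a scheme. A thickening of a scheme is a scheme, so $Z$ is a $p$-adic formal scheme.

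Let $x$ be a closed point of $\Spf B$. The ring $\widehat B_x$ is flat and reduced. So it has $\cO'$-points, and their kernels have zero intersection. By hypothesis these points all lift to $Z$. The fiber of $Z$ over $x$ is thus nonempty. Being a monomorphism to $x$, it is a single reduced point $z$ with the same residue field. Hence $\widehat B_x\to\widehat\cO_{Z,z}$ is surjective. It is also injective, since every $\cO'$-point factors through it. So modulo each power of $\varpi$, the map $Z\to\Spf B$ is \'etale, radicial and surjective.
\end{proof}

\begin{thm}\label{thm:main}
Let $\tau$ have a $\max\{2h,h+2\}$-generic lowest alcove presentation.
\begin{enumerate}
\item For every set $\Lambda$ of weights, the morphism $\iota$ of \eqref{eq:iota} induces an isomorphism
\[
[\tld M/T^\cJ]\ \xrightarrow{\ \sim\ }\ \cX^{\Lambda,\tau}.
\]
It sends an $\F'$-point $\cI_1A$ to a representation whose restriction to $G_{K_\infty}$ is $\bV(A)$. Thus $\tld M$ is a $T^\cJ$-torsor over both $\cX^{\Lambda,\tau}$ and $M(\Lambda,\nabla_{\ba_\tau})^{\wedge_p}$.
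\item If $\lambda$ is a regular weight and $\rhobar\in\cX^{\lambda,\tau}(\ovl\F_p)$ is semisimple, then the versal rings of $\cX^{\lambda,\tau}$ at $\rhobar$ are domains.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We apply Lemma \ref{lem:compare}. Both stacks are flat and have reduced versal rings. For $\cX^{\Lambda,\tau}$ this follows from Theorem \ref{thm:EG}(3). For $[\tld M/T^\cJ]$ it holds because $M$ is flat, reduced and excellent. The essential images on $\cO'$-points agree by Proposition \ref{prop:points}, and $\iota$ is fully faithful over finite local $\F$-algebras by Lemma \ref{lem:ff}.

It remains to check full faithfulness for $\cX^{\Lambda,\tau}$. Let $V$ and $W$ be two of its points over a finite local $\F$-algebra, and let $V\to W$ be a $G_{K_\infty}$-isomorphism. The two residual representations then have the same semisimplification $\rhobar$. By flatness, the residual representation of $V$ lifts to an $\cO'$-point after extension of scalars. By Proposition \ref{prop:points}, its restriction to $G_{K_\infty}$ has the form $\bV(A)$. So $\Hom_{G_K}(\rhobar\otimes\varepsilon,\rhobar)=0$ by Lemma \ref{lem:ss}(1). By Lemma \ref{lem:restrict}(1), the map $V\to W$ is $G_K$-equivariant.

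The description on $\F'$-points holds because $\Pi$ is the identity modulo $p$.

(2) Enlarging $E$, we may assume that $\rhobar$ is defined over $\F$. Take $\Lambda=\{\lambda\}$, and lift $\rhobar$ to a point $x=\cI_1A\in\tld M(\F)$. By Lemma \ref{lem:ss}(2), the image of $x$ in $M$ is a monomial point $\tld z$. The ring $\widehat\cO_{\tld M,x}$ is a power series ring over $\widehat\cO_{M,\tld z}$, so it is a domain by Theorem \ref{thm:unibranch}. By (1) it is a versal ring at $\rhobar$. Any two Noetherian versal rings with residue field $\F$ become isomorphic after adjoining power series variables, so they are all domains.
\end{proof}

\begin{rmk}\label{rmk:compare}
We explain how to read off the formulation in \cite{LLLM}. Let $U\subset\Gr_\cO^\cJ$ be open and stable under right translation by $T^\cJ$. Then $\tld M|_U$ is stable under both actions. It is a torsor over $(M\cap U)^{\wedge_p}$, and also over the open substack of $\cX^{\Lambda,\tau}$ whose $\ovl\F_p$-points have Frobenius matrix $A$ with $\cI A\in U$. For the standard charts $U=U(\tld z)$, this substack is the one denoted by $\cX(\tld z)$ in \cite{LLLM}. Those charts are defined as spaces of matrices, so $\tld M|_U=(T^\cJ\times(M\cap U))^{\wedge_p}$.

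When $\Lambda$ is the set of regular weights $\lambda'\leq\lambda$, we obtain the diagrams of \cite[Theorem 1.4.3]{LLLM} and the isomorphism in \cite[Theorem 7.3.2(2)]{LLLM}. When $\Lambda$ is the set of all weights $\lambda'\leq\lambda$, the scheme $M$ is closed in the naive local model, and we obtain the closed immersion in \cite[Theorem 7.3.2(1)]{LLLM}. The diagrams here are restrictions of one global diagram, which depends only on the presentation $(s,\mu)$ and on the choice of $K_\infty$.
\end{rmk}

\begin{thebibliography}{LLLM23}

\bibitem[BLL26]{BLL} R.~Bartlett, B.~V.~Le Hung and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem[EG21]{EG21} M.~Emerton and T.~Gee, \emph{``Scheme-theoretic images'' of morphisms of stacks}, Algebr. Geom. \textbf{8} (2021), 1--132.

\bibitem[EG23]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, Princeton University Press, 2023.

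\bibitem[FL23]{FL} T.~Feng and B.~V.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard Conjecture}, arXiv:2310.07006.

\bibitem[Fon90]{Fon} J.-M.~Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990, 249--309.

\bibitem[GeL12]{GL} A.~Genestier and V.~Lafforgue, \emph{Structures de Hodge--Pink pour les $\varphi/\mathfrak S$-modules de Breuil et Kisin}, Compos. Math. \textbf{148} (2012), 751--789.

\bibitem[GlL24]{GlL} I.~Gleason and J.~Louren\c{c}o, \emph{Tubular neighborhoods of local models}, Duke Math. J. \textbf{173} (2024), 723--743.

\bibitem[Kis06]{Kis06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 459--496.

\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008), 513--546.

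\bibitem[Kis09]{Kis09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009), 1085--1180.

\bibitem[LLLM18]{LLLM18} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. \textbf{212} (2018), 1--107.

\bibitem[LLLM23]{LLLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. \textbf{231} (2023), 1277--1488; arXiv:2007.05398.

\bibitem[PR09]{PR} G.~Pappas and M.~Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. \textbf{9} (2009), 625--663.

\bibitem[PZ13]{PZ} G.~Pappas and X.~Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. \textbf{194} (2013), 147--254.

\end{thebibliography}

\end{document}
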